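\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Compressible Navier--Stokes equations with white noise]{Global well-posedness of the one-dimensional compressible Navier--Stokes equations with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a periodic viscous gas in one space dimension, with pressure $a\rho^\gamma$, $\gamma\geq1$, driven by the force $\sqrt\rho\,\xi$, where $\xi$ is space-time white noise. For every initial density bounded above and away from zero, and every square integrable initial velocity, we prove that a global solution exists, is unique in law, and develops neither vacuum nor concentration. No renormalization is needed. In mass coordinates the problem is well posed path by path, and it remains so for the rougher noise $|\partial_x|^\kappa\xi$ if and only if $\kappa<\frac12$. The noise injects energy at an infinite rate and the density does not diffuse. We therefore work with a primitive of the effective velocity, prove an energy inequality on time steps adapted to the solution, and bound the number of steps by the dissipation.
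\end{abstract}

\maketitle

\section{Introduction}

When the particles of a fluid receive independent random kicks, the resulting force density is a space-time white noise multiplied by the square root of the density. This force appears in the hydrodynamics of randomly driven granular gases \cite{NETP} and in the momentum equation of the inertial Dean--Kawasaki model \cite{CSZ}. Its roughness is a serious obstacle. The model in \cite{CSZ} is solved only after both the noise and the square root have been smoothed, and Dean--Kawasaki equations of overdamped or kinetic type with true white noise have no solutions starting from smooth densities \cite{KLR,MRZ}.

Our subject is a viscous barotropic gas on $\T=\R/\mathbb Z$ under this force:
\begin{align}
&\partial_t\rho+\partial_y(\rho\fu)=0,\label{E1}\\
&\partial_t(\rho\fu)+\partial_y(\rho\fu^2+a\rho^\gamma)=\partial_y^2\fu+\sqrt\rho\,\xi.\label{E2}
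\end{align}
Here $\rho$ is the density, of total mass one, $\fu$ is the velocity, and $a>0$ and $\gamma\ge1$ are constants. The noise is $\xi=\partial_t\cW$, with $\cW$ a cylindrical Wiener process on $L^2(\T)$. In the mass coordinate $x\in\T$, the specific volume $v=1/\rho$ and the velocity $u$ satisfy
\begin{equation}\label{L0}
v_t=u_x,\qquad u_t+p(v)_x=\Big(\frac{u_x}{v}\Big)_x+\partial_tW,\qquad p(v)=av^{-\gamma},
\end{equation}
where $W$ is again a cylindrical Wiener process.

The deterministic theory for large data goes back to Kanel' \cite{KAN} and Kazhikhov--Shelukhin \cite{KS}; see also \cite{AKM}, and \cite{HOFF} for discontinuous data. Random forces were treated in one dimension by Tornatore--Fujita Yashima \cite{TF} and Coti Zelati--Glatt-Holtz--Trivisa \cite{CGT}, and with capillarity in \cite{DPS,PES}. For higher dimensions, see \cite{FMN,BH,SMITH,BFH}. In these works the noise is colored in space, so that it supplies energy at a finite rate and the energy balance gives the first estimate. With white noise this estimate is lost. Moreover, $u$ and $v$ are expected to be H\"older continuous in $x$ only with exponents below $\frac12$, so that the product $u_x\cdot v^{-1}$ has no classical meaning. There is a local theory of quasilinear singular stochastic equations \cite{OW,GH,GER}, with global results for some scalar equations \cite{FX,BGN}. It requires every unknown to diffuse, which is not the case in \eqref{L0}. To our knowledge, even local solvability with white noise has been open for the compressible Navier--Stokes equations.

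We prove global well-posedness, and we find how rough the noise in \eqref{L0} can be. Below, $\|\cdot\|_q$ is the norm of $L^q(\T)$, and an integral without limits is taken over $\T$.

A \emph{martingale solution} of \eqref{E1}--\eqref{E2} consists of a filtered probability space carrying $\cW$ and an adapted process $(\rho,\fu)$ with paths in $C([0,\infty);L^2\times L^2)$. We require that $\log\rho$ be almost surely bounded on bounded time intervals, and that the equations hold against smooth test functions, with the noise understood in the sense of It\^o.

\begin{theorem}\label{thmE}
Let $\log\rho_0\in L^\infty(\T)$, $\int\rho_0=1$ and $\fu_0\in L^2(\T)$. Then \eqref{E1}--\eqref{E2} has a global martingale solution with initial data $(\rho_0,\fu_0)$, and its law is unique. For all finite $T$ and $j\geq1$,
\[
\mathbb E\sup_{0\le t\le T}\Big(\|\log\rho\|_\infty+\int(\rho\fu^2+\rho^\gamma)\,dy\Big)^j<\infty .
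\]
\end{theorem}

More is true in mass coordinates. For smooth solutions $u_x/v=(\log v)_t$. Accordingly, given a path $W$ of distributions with $W(0)=0$, we call $(v,u)\in C([0,T];L^2\times L^2)$ a \emph{solution} of \eqref{L0} if $\log v$ is bounded and, for every $t$, in the sense of distributions,
\begin{equation}\label{L1}
\begin{gathered}
v(t)=v_0+\partial_x\int_0^tu\,ds,\\
u(t)-\partial_x\log v(t)+\partial_x\int_0^tp(v)\,ds=u_0-\partial_x\log v_0+W(t).
\end{gathered}
\end{equation}
We always assume that
\begin{equation}\label{data}
\log v_0\in L^\infty(\T),\qquad \int v_0=1,\qquad u_0\in L^2(\T),
\end{equation}
and we set
\[
\cH(v,u)=1+\|\log v\|_\infty+\|u\|_2^2+\int v^{1-\gamma},\qquad \cH_0=\cH(v_0,u_0).
\]
Let $(e_j)_{j\in\mathbb Z}$ be the real trigonometric basis of $L^2(\T)$, let $W^j$ be independent Brownian motions, and put
\[
W_\kappa=W^0+\sum_{j\ne0}|j|^\kappa W^je_j,\qquad\kappa\ge0 .
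\]
White noise is the case $\kappa=0$.

\begin{theorem}\label{thmL}
Assume \eqref{data} and let $W=W_\kappa$.

(i) If $\kappa<\frac12$, then almost surely \eqref{L0} has a unique global solution. It is adapted, and $\sup_{[0,T]}\cH(v,u)$ has moments of all orders. It is the almost sure limit in $C([0,T];L^2\times L^2)$ of the solutions driven by mollifications of $W_\kappa$.

(ii) If $\kappa\ge\frac12$, then almost surely \eqref{L0} has no solution on any interval $[0,T]$, $T>0$.
\end{theorem}

Both theorems rest on a deterministic result.

\begin{theorem}\label{thmD}
Let $\sigma,\delta\in(0,1)$ satisfy $4\sigma+\delta>2$, and assume \eqref{data}. Let $W=\partial_xB$, where $B(0)=0$ and
\[
\|B\|:=\sup_{0\le s<t\le T}\frac{\|B(t)-B(s)\|_{C^\delta(\T)}}{(t-s)^\sigma}<\infty .
\]
Then \eqref{L0} has a unique solution on $[0,T]$, and
\begin{equation}\label{mainbound}
\sup_{[0,T]}\cH(v,u)\le C(\cH_0+\|B\|)^\ell,
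\end{equation}
where $C$ and $\ell$ depend only on $a,\gamma,\sigma,\delta,T$. On sets where $\cH_0+\|B\|$ is bounded, the map $(v_0,u_0,B)\mapsto(v,u)$ is continuous from $L^2\times L^2\times C([0,T]\times\T)$ to $C([0,T];L^2\times L^2)$.
\end{theorem}

\begin{remark}
(i) Any constant viscosity and noise intensity are allowed, since the viscosity is normalized by rescaling time and $B$ may be of any size. Theorem \ref{thmD} also covers noise that is white in space and fractional in time with Hurst index greater than $\frac38$. The conservative noise $\partial_x\xi$ has the regularity of $\kappa=1$ and lies beyond the threshold.

(ii) The noise in \eqref{E2} is additive in mass coordinates, and we use this. We make no claim about other coefficients, such as $\rho\,\xi$, or about pathwise uniqueness for a prescribed Eulerian noise $\cW$.
\end{remark}

We now describe the proof. The combination $u-\partial_x\log v$ in \eqref{L1} is the effective velocity of \cite{KAN,BD}. Its equation contains no singular product. Integrating that equation in $x$ expresses $v$ explicitly through a primitive of $u$, as in \cite{KS}. The main task is thus to bound the energy. Following Da Prato--Debussche \cite{DD}, we subtract from $u$ a part of the noise that is regular in space. The rest of the noise has a primitive which is only bounded in $x$, but is H\"older continuous in time with an exponent $\alpha>\frac12$. We then cut time into $N$ steps, on each of which the specific volume changes by a small relative amount. On a step of length $h$, a linear estimate in $L^2(v\,dx)$ shows that the noise raises the energy by at most $Ch^{2\alpha-1}$, however degenerate $v$ may be. Hence the total $\cA$ of the energy, the dissipation and the integrated pressure satisfies
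\[
\cA\lesssim1+N^{2-2\alpha}.
\]
The second half of the argument is the converse bound
\[
N\lesssim\cA\,(1+\log\cA)^3 ,
\]
which comes from estimating third differences in time of the particle positions at all dyadic lags. Since $2-2\alpha<1$, the two inequalities close.

Splitting the noise at a scale that depends on the solution was used by Hairer--Rosati \cite{HR} for incompressible flow in two dimensions, and greedy partitions are familiar from rough differential equations \cite{CLL}. For uniqueness, we estimate the difference of two solutions one derivative below the energy level, as was done for other partially dissipative systems in \cite{LLT,LT}.

Section \ref{secpre} contains two lemmas. Sections \ref{secex} and \ref{secun} prove the existence and the uniqueness in Theorem \ref{thmD}. Theorems \ref{thmE} and \ref{thmL} are deduced in Section \ref{secsto}.

\section{Preliminaries}\label{secpre}

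If $\nu\ge0$ and $\int\nu=1$, then every $g\in H^1(\T)$ satisfies
\begin{equation}\label{poin}
\Big\|g-\int\nu g\Big\|_\infty\le\|g_x\|_2 .
\end{equation}

The first lemma splits the noise.

\begin{lemma}\label{split}
Let $\sigma,\delta$ and $B$ be as in Theorem \ref{thmD}, with $T=1$. There is $\alpha=\alpha(\sigma,\delta)\in(\frac12,1)$, $\alpha\ge\sigma$, with the following property. For each $\eta\in(0,1]$ one can write $B=b+\beta$, where $b\in C([0,1];C^2(\T))$, $b(0)=\beta(0)=0$, and
\[
|b_{xx}|\le\eta,\qquad\|\beta(t)-\beta(s)\|_\infty\le K|t-s|^\alpha,\qquad 1\le K\le C(\sigma,\delta,\eta)(1+\|B\|)^2 .
\]
\end{lemma}

\begin{proof}
Since $\sigma+\frac{\sigma\delta}{2-\delta}=\frac{2\sigma}{2-\delta}>\frac12$, there is $\vartheta\ge0$ such that $\vartheta(2-\delta)<\sigma$ and $\alpha:=\sigma+\vartheta\delta\in(\frac12,1)$. Extend $B$ to $t\in\R$ by its end values. Taking differences of mollifications in time at the scales $2^{-j}$, we obtain $B=\sum_{j\ge0}B_j$ with
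\[
\|B_j(t)\|_{C^\delta}+2^{-j}\|\partial_tB_j(t)\|_{C^\delta}\le C\|B\|2^{-j\sigma}.
\]
Let $S_j$ be mollification in $x$ at the scale $r2^{-j\vartheta}$, where $r>0$. Then
\begin{align*}
\|\partial_x^2S_jB_j\|_\infty&\le C\|B\|r^{\delta-2}2^{-j(\sigma-\vartheta(2-\delta))},\\
\|(I-S_j)B_j\|_\infty+2^{-j}\|\partial_t(I-S_j)B_j\|_\infty&\le C\|B\|r^\delta2^{-j\alpha}.
\end{align*}
The second line shows that $\sum(I-S_j)B_j$ is $\alpha$-H\"older in time with constant $C\|B\|r^\delta$. Let $b$ and $\beta$ be $\sum S_jB_j$ and $\sum(I-S_j)B_j$ minus their values at $t=0$, and choose $r^{2-\delta}=C(1+\|B\|)/\eta$ with $C$ large.
\end{proof}

For a function $G$ on $[0,h]$ with values in a Hilbert space, define
\[
|G|_*=\sup_{0\le s<t\le h}\frac{t^{\alpha-\frac12}\,\|G(t)-G(s)\|}{(t-s)^\alpha}.
\]
Then $\|G(t)-G(s)\|\le|G|_*|t-s|^{1/2}$. Also, $|G|_*\le h^{1/2}\sup\|G'\|$ when $G$ is Lipschitz. The next lemma is an energy inequality for a linear problem with a rough source. Its second step is the classical maximal H\"older regularity \cite{LUN}. It is essential that the constant does not depend on the operator.

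\begin{lemma}\label{linear}
Let $L\ge0$ be a self-adjoint operator with an orthonormal basis of eigenvectors in a real Hilbert space $H$. Let $p\in H$ and $U\in C([0,h];D(L))$, and set
\[
\theta(t)=-\int_0^tLU\,ds,\qquad G(t)=U(t)-U(0)+tp-\theta(t).
\]
Suppose that $|G|_*<\infty$, and let $\alpha'=\frac{2\alpha+1}4\in(\frac12,\alpha)$. Then there are $d\ge0$ and $k\in D(L)$ such that, with $C=C(\alpha)$,
\begin{gather}
\tfrac12\|L^{1/2}U(h)\|^2-\tfrac12\|L^{1/2}U(0)\|^2-\langle p,\theta(h)\rangle\le-\tfrac12d+C|G|_*^2,\label{la}\\
|\theta|_*^2+\sup_{[0,h]}\|L^{1/2}(U(t)-U(0)-tk)\|^2\le C(d+|G|_*^2),\label{lb}\\
h^2\|L^{1/2}k\|^2\le C(d+h\|p\|^2),\label{lc}\\
h^{2\alpha'-1}\|L^{\alpha'}U(h)\|^2\le C\big(\|L^{1/2}U(h)\|^2+d+|G|_*^2\big).\label{ld}
\end{gather}
\end{lemma}

\begin{proof}
Rescaling time and replacing $L,p,d,k$ by $hL,hp,hd,hk$, we may take $h=1$.

\emph{Step 1: the problem without source.} Let $\zeta=LU(0)+p$ and
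\begin{gather*}
U^0(t)=U(0)-\int_0^te^{-sL}\zeta\,ds,\qquad\theta^0(t)=U^0(t)-U(0)+tp,\\
d=\int_0^1\|\theta^0_t\|^2dt,\qquad k=-e^{-L}\zeta .
\end{gather*}
Then $\theta^0_t=p-e^{-tL}\zeta=-LU^0$ and $U^0_t=\theta_t^0-p$. Therefore
\begin{equation}\label{l1}
\tfrac12\|L^{1/2}U^0(1)\|^2-\tfrac12\|L^{1/2}U(0)\|^2-\langle p,\theta^0(1)\rangle=-d .
\end{equation}
Consider one eigenvector, with eigenvalue $\lambda$, and let $p,\zeta$ stand for the corresponding components. Put $\bar e=\int_0^1e^{-t\lambda}dt$ and $\omega=\min(\lambda^2,\lambda^{-1})$. The variance of $t\mapsto e^{-t\lambda}$ on $[0,1]$ is comparable to $\omega$. Hence the contribution $d_\lambda$ of this eigenvector to $d$ satisfies
\[
(p-\bar e\zeta)^2+\omega\zeta^2\le Cd_\lambda .
\]
For $0\le t\le1$ we have the elementary bounds
\begin{gather*}
t(\bar e-e^{-t\lambda})^2+\min(1,\lambda)^2\bar e^2+\lambda\Big(\int_0^t(e^{-s\lambda}-e^{-\lambda})\,ds\Big)^2\le C\omega,\\
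\lambda e^{-2\lambda}\le C\bar e^2 .
\end{gather*}
Summing over the eigenvectors, we obtain \eqref{lc} and
\begin{equation}\label{l2}
t\|\theta^0_t(t)\|^2+\|L(1+L)^{-1}p\|^2+\|L^{1/2}(U^0(t)-U(0)-tk)\|^2\le Cd .
\end{equation}
In particular $\|\theta^0(t)-\theta^0(s)\|\le C\sqrt d\,(t-s)t^{-1/2}$ for $s<t$, and so $|\theta^0|_*^2\le Cd$.

\emph{Step 2: the response to the source.} Let $Z=U-U^0$ and $\psi=\theta-\theta^0$. Then $Z=\psi+G$, $\psi_t=-LZ$ and $Z(0)=G(0)=0$. For $0\le s<t$, with $\tau=t-s$, Duhamel's formula gives
\begin{equation}\label{l3}
Z(t)=e^{-\tau L}\big(Z(s)+G(t)-G(s)\big)+\int_0^\tau Le^{-\varrho L}\big(G(t)-G(t-\varrho)\big)\,d\varrho .
\end{equation}
Take $s=0$ and use $\|L^\mu e^{-\varrho L}\|\le C\varrho^{-\mu}$. This yields
\begin{equation}\label{l4}
\|L^\mu Z(t)\|\le C|G|_*\,t^{\frac12-\mu},\qquad\mu\in\{0,\tfrac12,\alpha'\}.
\end{equation}
For $s>0$, formula \eqref{l3} gives $\|Z(t)-e^{-\tau L}Z(s)\|\le C|G|_*\tau^\alpha t^{\frac12-\alpha}$. Next apply $I-e^{-\tau L}$ to formula \eqref{l3} on the interval $[0,s]$. We get
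\begin{align*}
\|(I-e^{-\tau L})Z(s)\|&\le C|G|_*s^{\frac12-\alpha}\Big(\min\big(1,\tfrac\tau s\big)s^\alpha+\int_0^s\min\big(1,\tfrac\tau\varrho\big)\varrho^{\alpha-1}d\varrho\Big)\\
&\le C|G|_*s^{\frac12-\alpha}\min(\tau,s)^\alpha\le C|G|_*\tau^\alpha t^{\frac12-\alpha}.
\end{align*}
The last inequality is checked separately for $s\ge t/2$ and $s<t/2$. Thus $|Z|_*+|\psi|_*\le C|G|_*$. Together with Step 1 and \eqref{l4}, this proves \eqref{lb}. It also proves \eqref{ld}, because $\|L^{\alpha'}U^0(1)\|\le\|L^{1/2}U^0(1)\|+\|LU^0(1)\|$.

\emph{Step 3: the energy.} By \eqref{l1}, the left side of \eqref{la} equals
\[
-d+\langle LU^0(1),Z(1)\rangle+\tfrac12\|L^{1/2}Z(1)\|^2-\langle p,\psi(1)\rangle .
\]
With $\bar Z=\int_0^1Z\,dt$ we have $\psi(1)=-L\bar Z$, and hence
\[
-\langle p,\psi(1)\rangle=\langle L(1+L)^{-1}p,\bar Z-\psi(1)\rangle .
\]
By \eqref{l2} and \eqref{l4}, the last three terms add up to at most $C\sqrt d\,|G|_*+C|G|_*^2$. Young's inequality gives \eqref{la}.
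\end{proof}

\section{Global existence}\label{secex}

In this section $T=1$. Subtracting a constant from $u$, we assume that $\int u_0=0$. The letter $C$ denotes constants depending only on $a,\gamma,\sigma,\delta$.

Let $U_0$ be the primitive of $u_0$ with mean zero. Define
\begin{equation}\label{defV}
Q(t)=\int_0^tp(v)\,ds,\qquad V=U_0+\log v-\log v_0-Q .
\end{equation}
The second equation in \eqref{L1} says exactly that $u=\partial_x(V+B)$. For smooth solutions, $\partial_t(v^\gamma e^{-\gamma V})=\gamma ae^{-\gamma V}$. This gives the formula of Kazhikhov--Shelukhin type
\begin{equation}\label{rep}
v^\gamma(t)=v^\gamma(s)e^{\gamma(V(t)-V(s))}+\gamma a\int_s^te^{\gamma(V(t)-V(s'))}ds',\qquad s\le t .
\end{equation}

\begin{proposition}\label{smooth}
If $v_0>0$, $u_0$ and $B$ are smooth, then \eqref{L0} has a smooth solution on $[0,1]$ with $v>0$.
\end{proposition}

This is classical \cite{KAN,KS,AKM}, and we only recall why a local solution continues. The usual energy estimate bounds $\|u\|_2$ and $\int vp(v)$. The identity
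\[
\frac d{dt}\int v(V+B)=-\|u\|_2^2-\int vp(v)+\int vB_t
\]
and \eqref{poin} then bound $V$, and \eqref{rep} bounds $\log v$. Higher norms follow by standard energy estimates.

We now estimate such a smooth solution in terms of $\cH_0$ and $\|B\|$ alone. Write $B=b+\beta$ as in Lemma \ref{split}, with $\eta$ to be fixed later. Set
\[
U=V+\beta,\qquad w=U_x=u-b_x,\qquad f=b_{xx}.
\]
Then $U\in C([0,1];C^2(\T))$ and
\begin{equation}\label{sys}
v_t=U_{xx}+f,\qquad|f|\le\eta,\qquad\int v=1 .
\end{equation}
With $e(v)=\int_1^v(p(1)-p(z))\,dz\geq a(v-1-\log v)\ge0$, define
\[
E(t)=1+\tfrac12\|w(t)\|_2^2+\int e(v(t)),\qquad E_*=\sup_{[0,1]}E,\qquad\Lambda(t)=\|p(v(t))\|_\infty .
\]
Note that $\int vp(v)\le CE$, $\Lambda\ge a$ and $E(0)\le C\cH_0$.

We call an interval $I=[t_0,t_0+h]\subset[0,1]$ \emph{admissible} if
\[
\sup_{t\in I}\|V(t)-V(t_0)\|_\infty\le\eps\qquad\text{and}\qquad h\Lambda(t_0)\le\eps .
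\]
By \eqref{rep}, on such an interval
\begin{equation}\label{ratio}
|\log v(t)-\log v(t_0)|\le3\eps .
\end{equation}

\begin{proposition}[One step]\label{step}
There is $\eps\in(0,1)$, depending only on $a,\gamma,\alpha$, such that the following holds, with constants independent of $\eta$. Let $I$ be admissible, and put
\[
q=\int_I\!\int p(v)\,dx\,dt,\qquad r=K^2h^{2\alpha-1}+\eta q .
\]
Then there are $m\ge r$ and $z\in L^2(\T)$ such that, for $s,t\in I$,
\begin{gather}
E(t_0+h)+\tfrac14m\le E(t_0)+Cr,\label{sa}\\
\big\|\sqrt{v(t)}-\sqrt{v(s)}\big\|_2^2\le Cm|t-s|,\label{sb}\\
\|w(t)-w(t_0)-(t-t_0)z\|_2^2\le Cm,\label{sc}\\
\Big|\int v(t_0)\big(V(t)-V(t_0)\big)\Big|\le C(m+hE_*),\label{sd}\\
\|U(t)-U(s)\|_1\le C(m+q).\label{se}
\end{gather}
If $\gamma=1$, then also $h^2\|z\|_2^2\le C(m+q)$.
\end{proposition}

\begin{proof}
Shift time so that $t_0=0$. Let $\nu=v(0)$, $p_0=p(\nu)$, $H=L^2(\nu\,dx)$ and $L=-\nu^{-1}\partial_x^2$. Then $\|L^{1/2}g\|_H=\|g_x\|_2$. We apply Lemma \ref{linear} to $U$ and $p_0$.

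Put $\phi=v/\nu-1$, so that $|\phi|\le C\eps$ and $\int\nu\phi=0$. By \eqref{sys} and \eqref{defV},
\begin{gather*}
\phi=\theta+F,\qquad F(t)=\nu^{-1}\int_0^tf\,ds,\\
G=\big(\beta-\beta(0)\big)+F+\big(\log(1+\phi)-\phi\big)-\int_0^t(p(v)-p_0)\,ds .
\end{gather*}
We estimate the four terms of $G$. Since $\int\nu=1$, the first has $|\cdot|_*\le Kh^{\alpha-1/2}$. Jensen's inequality gives $1\le\int\nu^{-1}\le\int\nu^{-\gamma}$, and so, by \eqref{ratio},
\begin{equation}\label{hq}
h\int\nu^{-1}\le Cq .
\end{equation}
Hence $|F|_*^2\le C\eta^2q$. The third term has $|\cdot|_*\le C\eps|\phi|_*$. The fourth has
\[
|\cdot|_*\le Ch^{1/2}\Lambda(0)\sup_I\|\phi\|_H\le Ch\Lambda(0)|\phi|_*\le C\eps|\phi|_* .
\]
Here $|\phi|_*$ is finite because $v$ is smooth. Thus $|G|_*^2\le C(r+\eps^2|\phi|_*^2)$, while \eqref{lb} gives $|\phi|_*^2\le C(d+r+|G|_*^2)$. For small $\eps$ it follows that
\begin{equation}\label{Gphi}
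|G|_*^2\le C(r+\eps^2d),\qquad|\phi|_*^2\le C(d+r).
\end{equation}

By Taylor's formula and $\int\nu\phi=0$,
\begin{align*}
\int\big(e(v(h))-e(\nu)\big)&\le-\langle p_0,\phi(h)\rangle_H+C\Lambda(0)\|\phi(h)\|_H^2\\
&\le-\langle p_0,\theta(h)\rangle_H+C\eta q+C\eps|\phi|_*^2 .
\end{align*}
Combining this with \eqref{la} and \eqref{Gphi}, we get
\[
E(h)-E(0)\le-\tfrac12d+C\eps d+Cr .
\]
Fix $\eps$ small, and set $m=d+r$ and $z=k_x$. Then \eqref{sa} holds. Estimate \eqref{sb} follows from \eqref{Gphi}, and \eqref{sc} follows from \eqref{lb}.

For \eqref{sd}, write
\[
\int\nu\big(V(t)-V(0)\big)=\int\nu\big(\log(1+\phi)-\phi\big)-\int_0^t\!\!\int\nu p(v),
\]
and use $\|\phi\|_H^2\le Cmh$. For \eqref{se}, note that $\|\phi(t)\|_1\le\|\phi(t)\|_H(\int\nu^{-1})^{1/2}\le C\sqrt{mq}$ by \eqref{hq}, and that $Kh^\alpha\le m$. Finally, if $\gamma=1$, then $h\|p_0\|_H^2=ah\int p_0\le Cq$, and the last claim is \eqref{lc}.
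\end{proof}

Set $t_0=0$, and let $t_{n+1}\le1$ be the largest time for which $I_n=[t_n,t_{n+1}]$ is admissible. Since the solution is smooth, $t_N=1$ for some finite $N$. Let $h_n,q_n,r_n,m_n,z_n$ be the quantities attached to $I_n$, and put
\[
\omega_n=\sup_{t\in I_n}\|V(t)-V(t_n)\|_\infty,\qquad\cA=E_*+\sum_{n<N}(m_n+q_n).
\]
By maximality,
\begin{equation}\label{stop}
\omega_n=\eps\quad\text{or}\quad h_n\Lambda(t_n)=\eps,\qquad n\le N-2 .
\end{equation}

\begin{proposition}[The energy in terms of the number of steps]\label{energy}
If $\eta$ is small enough, depending only on $a,\gamma,\alpha$, then
\[
\cA\le C\big(E(0)+K^2N^{2-2\alpha}\big).
\]
\end{proposition}

\begin{proof}
Let $M=\sum m_n$ and $\Pi=\sum q_n=\int Q(1)$. We sum \eqref{sa} over $n$, and we also apply it to the admissible intervals $[t_n,t]$, $t\in I_n$. Since $\sum h_n^{2\alpha-1}\le N^{2-2\alpha}$, this gives
\begin{equation}\label{en1}
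E_*+M\le C\big(E(0)+K^2N^{2-2\alpha}+\eta\Pi\big).
\end{equation}
To bound $\Pi$, consider $\mathcal J(t)=\int vU$. Using $v_t=u_x$, we find
\begin{align*}
\mathcal J(t_{n+1})-\mathcal J(t_n)={}&\int v(t_n)\big(V(t_{n+1})-V(t_n)\big)+\int v(t_n)\big(\beta(t_{n+1})-\beta(t_n)\big)\\
&-\int_{I_n}\!\int u(t)\,w(t_{n+1})\,dx\,dt .
\end{align*}
By \eqref{sd}, the bound $Kh_n^\alpha\le m_n$ and $\|u\|_2^2\le CE_*$, the right side is at most $C(m_n+h_nE_*)$ in absolute value. Summing and using \eqref{poin}, we get $|\int(U(1)-U_0)|\le C(M+E_*)$. By \eqref{defV},
\[
\Pi=\int\log v(1)-\int\log v_0-\int\big(U(1)-U_0\big)+\int\beta(1).
\]
Here $\int\log v(1)\le0$, $-\int\log v_0\le CE(0)$ and $|\beta(1)|\le\sum Kh_n^\alpha\le M$. Hence $\Pi\le C(M+E_*)$. For small $\eta$, the last term of \eqref{en1} can be absorbed.
\end{proof}

From now on $\eta$ is fixed. We turn to the converse bound, and we use the notation
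\[
R=1+\|\log v_0\|_\infty,\qquad\cL=R+K+\log\cA,\qquad\cS=\sum_{n<N}h_n\|z_n\|_2 .
\]

\begin{proposition}\label{count1}
We have $N\le C(R+\cA+\cS)$.
\end{proposition}

\begin{proof}
By \eqref{rep}, $v^\gamma(t_{n+1})\ge e^{-2\gamma\omega_n}(v^\gamma(t_n)+\gamma ah_n)$. Taking the minimum over $x$ gives
\[
\log\Lambda(t_{n+1})+\log\big(1+\gamma h_n\Lambda(t_n)\big)\le\log\Lambda(t_n)+2\gamma\omega_n .
\]
We sum over $n$ and use $\Lambda\ge a$ and \eqref{stop}. The result is $N\le C(R+\sum\omega_n)$. Applying \eqref{poin} with $\nu=v(t_n)$ to $U(t)-U(t_n)$, and using \eqref{sc}, \eqref{sd} and $Kh_n^\alpha\le m_n$, we obtain
\[
\omega_n\le C\big(m_n+h_nE_*+\sqrt{m_n}\big)+h_n\|z_n\|_2 .
\]
Hence $N\le C(R+\cA+\sqrt{N\cA}+\cS)$, and Young's inequality completes the proof.
\end{proof}

When $\gamma=1$, the last statement of Proposition \ref{step} gives $\cS\le C\sqrt{N\cA}$. When $\gamma>1$, the acceleration $z_n$ is not controlled by what happens during the step $I_n$, and longer time scales must be used. We first show that there are only $C\cL$ relevant dyadic scales.

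\begin{lemma}\label{scales}
Let $\gamma>1$. Then $|\log v|\le C\cL$, and $h_n\ge e^{-C\cL}$ for $n\le N-2$.
\end{lemma}

\begin{proof}
If $|x-x'|\le1/(2E_*)$, then $|V(t,x)-V(t,x')|\le1+2K$ for all $t$, since $\|U_x\|_2^2\le2E_*$ and $|\beta|\le K$. By \eqref{rep} with $s=0$, it follows that
\[
|\log v(t,x)-\log v(t,x')|\le C(R+K).
\]
Together with $\int v=1$ and $\int v^{1-\gamma}\le CE_*$, this proves the first claim.

By that claim, \eqref{defV} and \eqref{sb}, we have $\|U(t)-U(t_n)\|_2\le e^{C\cL}h_n^{1/2}$ on $I_n$. The inequality $\|g\|_\infty^2\le\|g\|_2^2+2\|g\|_2\|g_x\|_2$ then gives $\omega_n\le e^{C\cL}h_n^{1/4}$. Also $\Lambda\le e^{C\cL}$. The second claim now follows from \eqref{stop}.
\end{proof}

Let $Y(t)=\int_0^tU\,ds$ and $\Delta_\tau g(t)=g(t+\tau)-g(t)$. For an interval $J\subset[0,1]$, let $n(J)$ be the number of steps $I_n$ that meet $J$. Let $\mu(J)$ be the sum of $m_n+q_n$ over those steps.

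\begin{lemma}[Third differences]\label{third}
Let $\gamma>1$, and let $J\subset[0,1]$ be a closed interval of length $4\tau$. If $[t,t+3\tau]\subset J$, then
\[
\|\Delta_\tau^3Y_x(t)\|_2^2\le C\cL\,\tau^2\,n(J)\,\mu(J).
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu(J)$. The following bounds hold for $s,s'\in J$:
\begin{equation}\label{Jb}
\begin{gathered}
\big\|\sqrt{v(s)}-\sqrt{v(s')}\big\|_2^2\le C\tau\mu,\qquad\|U(s)-U(s')\|_1\le C\mu,\\
\int_J\Lambda\,dt\le Cn(J),\qquad K^2\tau^{2\alpha-1}\le\mu .
\end{gathered}
\end{equation}
The first follows from \eqref{sb} and the Cauchy--Schwarz inequality. The second follows from \eqref{se}, and the third from admissibility and \eqref{ratio}. The last holds because $m_n\ge K^2h_n^{2\alpha-1}$, the steps cover $J$, and $h\mapsto h^{2\alpha-1}$ is subadditive.

We need an elementary inequality. Let $v_1,\dots,v_4>0$, $A=\max\sqrt{v_i}$ and $\Theta=A-\min\sqrt{v_i}$. Then
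\[
\min\big(1,|\log v_1-\log v_2|\big)\,|v_3-v_4|\le8\Theta^2 .
\]
Indeed, $|v_3-v_4|\le2A\Theta$. If $\Theta\le A/2$, then $|\log v_1-\log v_2|\le4\Theta/A$; otherwise $A\le2\Theta$. By \eqref{Jb}, it follows that, whenever $s,s+\tau\in J$,
\begin{equation}\label{four}
\int\min\big(1,|\Delta_\tau\log v(s)|\big)\,|\Delta_\tau^3v(t)|\,dx\le C\tau\mu .
\end{equation}

Let $y=\Delta_\tau^3Y(t)=\int_t^{t+\tau}\Delta_\tau^2U\,ds$. By \eqref{sys},
\[
y_{xx}=\Delta_\tau^3v(t)-\int_t^{t+\tau}\Delta_\tau^2f\,ds .
\]
Hence
\[
\|y_x\|_2^2=-\int yy_{xx}\le\int|y|\,|\Delta_\tau^3v(t)|+4\tau\|y\|_1 .
\]
The last term is at most $C\tau^2\mu$, by \eqref{Jb}. For the other term, we use \eqref{defV} and $\Delta_\tau^2Q(s)=\int_s^{s+\tau}\Delta_\tau p(v)\,ds'$ to get, pointwise in $x$,
\[
|y|\le\int_t^{t+2\tau}\big(|\Delta_\tau\log v(s)|+\tau|\Delta_\tau p(v)(s)|\big)\,ds+2K\tau^{1+\alpha}.
\]
By Lemma \ref{scales}, the integrand is at most
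\[
C\big(\cL+\tau\Lambda(s)+\tau\Lambda(s+\tau)\big)\min\big(1,|\Delta_\tau\log v(s)|\big).
\]
Moreover $\|\Delta_\tau^3v(t)\|_1\le C\sqrt{\tau\mu}$, by \eqref{Jb} and $\int v=1$. Therefore \eqref{four} and \eqref{Jb} give
\[
\int|y|\,|\Delta_\tau^3v(t)|\le C\big(\cL+n(J)\big)\tau^2\mu+CK\tau^{1+\alpha}\sqrt{\tau\mu}\le C\cL\tau^2n(J)\mu .\qedhere
\]
\end{proof}

\begin{proposition}[The number of steps in terms of the energy]\label{count2}
For every $\gamma\ge1$, we have $N\le C\cL^3\cA$.
\end{proposition}

\begin{proof}
By Proposition \ref{count1} and Young's inequality, it suffices to show that
\begin{equation}\label{Sb}
\cS\le C\cL^{3/2}\sqrt{N\cA}.
\end{equation}
We have seen this for $\gamma=1$, so let $\gamma>1$. By \eqref{sc}, the last step contributes at most $C\sqrt\cA$ to $\cS$.

Consider the steps with $n\le N-2$ and $t_n\le\frac12$. Let $I_n'\subset[0,\frac34]$ be the first quarter of $I_n$, and let $\tau_n$ be the power of $2$ in $(h_n/16,h_n/8]$. Define the averaged acceleration
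\[
g_\tau(t)=\tau^{-2}\Delta_\tau^2Y_x(t)=\tau^{-2}\int_t^{t+\tau}\Delta_\tau w\,ds .
\]
For $t\in I_n'$ we have $[t,t+2\tau_n]\subset I_n$. So \eqref{sc} gives
\[
\|z_n-g_{\tau_n}(t)\|_2\le C\sqrt{m_n}/h_n .
\]
At the largest scale, $\|g_{1/8}(t)\|_2\le C\sqrt\cA$. Two consecutive scales are related by the identity
\[
g_{2\tau}(t)-g_\tau(t)=\frac1{4\tau^2}\big(\Delta_\tau^3Y_x(t+\tau)+3\Delta_\tau^3Y_x(t)\big).
\]
For $\tau\le\frac1{16}$ and $t\le\frac34$, apply Lemma \ref{third} with $J_t=[t,t+4\tau]\subset[0,1]$. Let $A_\tau$ be the union of those $I_n'$ for which $\tau_n\le\tau$. We telescope from $\tau_n$ to $\frac18$, integrate over $I_n'$, and sum over the steps under consideration. This gives
\begin{equation}\label{tele}
\sum h_n\|z_n\|_2\le C\sqrt{N\cA}+C\cL^{1/2}\sum_\tau\frac1\tau\int_{A_\tau}\sqrt{n(J_t)\,\mu(J_t)}\,dt .
\end{equation}
Here $\tau$ runs over the powers of $2$ in $[e^{-C\cL},\frac1{16}]$, by Lemma \ref{scales}. There are at most $C\cL$ of them.

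Fix $\tau$ and any step $I_i$. We claim that the set of $t\in A_\tau$ for which $J_t$ meets $I_i$ has measure at most $20\tau$. This set lies in $[t_i-4\tau,t_{i+1}]$, which proves the claim if $h_i\le16\tau$. If $h_i>16\tau$, then $A_\tau$ does not meet the interior of $I_i$, and the measure is at most $4\tau$. Consequently
\[
\int_{A_\tau}n(J_t)\,dt\le20\tau N,\qquad\int_{A_\tau}\mu(J_t)\,dt\le20\tau\cA .
\]
By the Cauchy--Schwarz inequality, the right side of \eqref{tele} is at most $C\cL^{3/2}\sqrt{N\cA}$.

For the steps with $t_n>\frac12$, use the last quarter of $I_n$, the function $g_\tau(t-2\tau)$ and the window $[t-4\tau,t]$. The argument is the mirror image of the one above, since Lemma \ref{third} allows any position of $[t,t+3\tau]$ in $J$. This proves \eqref{Sb}.
\end{proof}

The two halves can now be combined.

\begin{corollary}\label{apriori}
Smooth solutions satisfy \eqref{mainbound} on $[0,1]$. Moreover, there are $c>0$, depending only on $\sigma$ and $\delta$, and $C_*$, depending in addition on $a$, $\gamma$ and an upper bound for $\cH_0+\|B\|$, such that
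\begin{equation}\label{compact}
\begin{gathered}
\|V(t)-V(s)\|_\infty\le C_*|t-s|^{1/4},\qquad t\|u(t)\|_{H^{\alpha-1/2}}\le C_*,\\
\|u(t)\|_2\le\|u_0\|_2+C_*t^c .
\end{gathered}
\end{equation}
\end{corollary}

\begin{proof}
Propositions \ref{energy} and \ref{count2} give
\[
\cA\le C\cH_0+CK^2(\cL^3\cA)^{2-2\alpha}.
\]
Choose $\vartheta>0$ with $(1+3\vartheta)(2-2\alpha)<1$. Since $\cL\le C(R+K)\cA^\vartheta$, Young's inequality bounds $\cA$, and then $N$, by a constant times a power of $\cH_0+K$. By \eqref{ratio}, $|\log v|\le R+3\eps N$. In view of the bound on $K$ in Lemma \ref{split}, this proves \eqref{mainbound}.

By \eqref{sb}, $v$ is bounded in $C^{1/2}([0,1];L^2)$. Hence so are $V$ and $U$. Since $U$ is bounded in $H^1$, interpolation gives the first estimate in \eqref{compact}. Thus there is $h_*\ge1/C_*$ such that every interval of length $h\le h_*$ is admissible. On such an interval, $r\le C_*h^{2\alpha-1}$, and $m\le C_*$ by \eqref{sa}.

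Apply \eqref{ld} and \eqref{Gphi} on $[t-\min(t,h_*),t]$. We obtain $\|L^{\alpha'}U(t)\|_H\le C_*t^{1/2-\alpha'}$. By interpolation between $H=L^2$ and $D(L)=H^2$, we have $D(L^{\alpha'})=H^{2\alpha'}$, with constants depending only on $\|\log\nu\|_\infty$. Since $2\alpha'-1=\alpha-\frac12$ and $|b_{xx}|\le1$, the second estimate follows.

For the third estimate it suffices to consider $t\le h_*$. By \eqref{sa} on $[0,t]$ and the H\"older continuity of $v$,
\[
\|w(t)\|_2^2\le\|u_0\|_2^2+C_*(t^{2\alpha-1}+t^{1/2}).
\]
Finally, $\|b_x(t)\|_2^2\le\|b(t)\|_\infty\|b_{xx}(t)\|_\infty\le C_*t^\sigma$.
\end{proof}

\begin{proof}[\textbf{Proof of existence in Theorem \ref{thmD}}]
Mollify $v_0$, $u_0$ and $B$, and subtract from the mollified $B$ its initial value. We obtain smooth data with $(v_0^j,u_0^j)\to(v_0,u_0)$ in $L^2\times L^2$ and $B^j\to B$ uniformly, and with $\cH(v_0^j,u_0^j)+\|B^j\|\le C(\cH_0+\|B\|)$. Let $(v^j,u^j)$ be the solutions given by Proposition \ref{smooth}.

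By Corollary \ref{apriori}, the functions $V^j+B^j$ are bounded in $H^1$ and equicontinuous in time. Along a subsequence, $V^j$ therefore converges uniformly on $[0,1]\times\T$. Then $v^j\to v$ in $C([0,1];L^2)$ by \eqref{rep}, and $u^j=\partial_x(V^j+B^j)\to u$ in $C([0,1];H^{-1})$.

By the second estimate in \eqref{compact}, $u^j\to u$ in $C([s,1];L^2)$ for each $s>0$. If $s_j\to0$, then $u^j(s_j)\rightharpoonup u_0$ in $L^2$, and the third estimate in \eqref{compact} makes this convergence strong. In the same way, $u(t)\to u_0$ in $L^2$ as $t\to0$. Hence $u^j\to u$ in $C([0,1];L^2)$.

Since $\log v^j$ is uniformly bounded, we may pass to the limit in \eqref{L1}, and also in \eqref{mainbound}, \eqref{rep} and \eqref{compact}. This gives a solution on $[0,1]$. For general $T$, extend $B$ by its final value and repeat the construction on consecutive unit intervals.
\end{proof}

\section{Uniqueness of solutions}\label{secun}

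The difference of two velocities need not lie in $H^1$, so we compare particle positions instead.

\begin{proof}[\textbf{Proof of uniqueness and continuity in Theorem \ref{thmD}}]
Let $(v,u)$ and $(\tilde v,\tilde u)$ be solutions with the same data and the same $W$. Put $D(t)=\int_0^t(u-\tilde u)\,ds$. By \eqref{L1},
\[
D_x=v-\tilde v,\qquad D_t=\partial_x\big(\log v-\log\tilde v-Q+\tilde Q\big).
\]
Thus $D\in C^1([0,T];L^2)\cap C([0,T];H^1)$. Testing the second equation with $D$ gives
\[
\tfrac12\|D(t)\|_2^2+\int_0^t\!\!\int(v-\tilde v)(\log v-\log\tilde v)=\int_0^t\!\!\int(v-\tilde v)(Q-\tilde Q).
\]
Both $v$ and $\tilde v$ are bounded above and away from zero. Hence, with a constant $C'$ depending on these bounds and on $T$,
\[
\int_0^t\|v-\tilde v\|_2^2\,ds\le C'\int_0^t\|Q-\tilde Q\|_2^2\,ds\le C'\int_0^t\!\!\int_0^s\|v-\tilde v\|_2^2\,ds'\,ds .
\]
Gronwall's inequality gives $v=\tilde v$. Then $D=0$, and so $u=\tilde u$.

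Every solution is therefore the one constructed in Section \ref{secex}, and it satisfies \eqref{mainbound}, \eqref{rep} and \eqref{compact}. The compactness argument in that section used only these properties. Applied to a convergent sequence of data with $\cH_0+\|B\|$ bounded, it shows that every subsequence of solutions has a further subsequence converging to the solution with the limiting data. This proves continuity on $[0,1]$, and on $[0,T]$ by iteration.
\end{proof}

\section{The stochastic equations}\label{secsto}

\begin{proof}[\textbf{Proof of Theorem \ref{thmL}}]
Subtracting $W^0(t)$ from $u$ removes the zero mode of the noise. The rest of $W_\kappa$ is $\partial_xB$, where $B$ has mean zero and Fourier coefficients of size $|j|^{\kappa-1}|W^j(t)|$.

(i) The field $B$ is Gaussian, and
\begin{align*}
&\mathbb E|B(t,x)-B(s,x)-B(t,x')+B(s,x')|^2\\
&\qquad\le C|t-s|\sum_{j\ne0}|j|^{2\kappa-2}\min(1,j^2|x-x'|^2)\le C|t-s|\,|x-x'|^{1-2\kappa}.
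\end{align*}
By Kolmogorov's criterion in two parameters, $\|B\|$ has moments of all orders whenever $\sigma<\frac12$ and $\delta<\frac12-\kappa$. Fix such a $\delta>0$, and take $\sigma$ so close to $\frac12$ that $4\sigma+\delta>2$. Theorem \ref{thmD} now gives existence, uniqueness and the moment bounds. Mollifications of $B$ converge uniformly and have bounded norms, so the corresponding solutions converge. By the continuity statement, the solution on $[0,t]$ is a measurable function of the noise on $[0,t]$, and hence it is adapted.

(ii) If a solution exists up to time $t>0$, then \eqref{L1} shows that $B(t)$ is a bounded function. But $\sum|j|^{2\kappa-2}=\infty$ for $\kappa\ge\frac12$. By the theorem of Paley and Zygmund \cite[Chapter 5]{KAH}, a trigonometric series with independent centered Gaussian coefficients, whose variances have infinite sum, is almost surely not the Fourier series of an integrable function. It remains to apply this for all rational $t>0$.
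\end{proof}

Passing to Eulerian coordinates needs some care, because the inverse of the particle map is not regular enough to be used in test functions for the term $\partial_y^2\fu$. We avoid this by turning the momentum equation into a continuity equation.

\begin{proof}[\textbf{Proof of Theorem \ref{thmE}}]
We show that martingale solutions of \eqref{E1}--\eqref{E2} correspond to adapted solutions of \eqref{L0} with $W$ a cylindrical Wiener process. All functions are lifted to $\R$. By stopping, we may assume that the norms in the definitions of solutions are bounded.

\emph{Step 1: coordinates and noise.} Given $(v,u)$ with $v_t=u_x$, or $(\rho,\fu)$ satisfying \eqref{E1}, define respectively
\[
X(t,x)=\int_0^xv_0+\int_0^tu\,ds,\qquad\chi(t,y)=\int_0^y\rho_0-\int_0^t\rho\fu\,ds .
\]
Then $X_x=v$ and $\chi_y=\rho$, so these maps are bi-Lipschitz in space. The two descriptions are equivalent through
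\[
\chi(t,\cdot)=X(t,\cdot)^{-1},\qquad\rho(t,X)=1/v,\qquad\fu(t,X)=u ;
\]
see \cite{WAG}. Indeed, for mutually inverse maps and $\varphi'\in C_c^\infty(\R)$,
\[
\int_\R\big(\varphi(\chi(t,y))-\varphi(\chi(0,y))\big)\,dy=-\int_\R\varphi'(x)\big(X(t,x)-X(0,x)\big)\,dx ,
\]
and the same holds with $X$ and $\chi$ interchanged. Differentiating in $t$ shows that $X_t=u$ if and only if $\chi_t=-\rho\fu$. Continuity in $L^2$ is preserved by this change of variables.

The operator $\mathcal O_t\psi=\sqrt v\,\psi(X)$ is unitary on $L^2(\T)$ and progressively measurable. By L\'evy's characterization, the relation
\[
\int_0^t\langle\psi,d\cW\rangle=\int_0^t\langle\mathcal O_s\psi,dW\rangle
\]
defines a cylindrical Wiener process $\cW$ from a cylindrical Wiener process $W$, and conversely. It extends to progressively measurable integrands. Note that $\mathcal O_t(\sqrt\rho\,\psi)=\psi(X)$.

\emph{Step 2: integrated momentum equations.} For $y<y'$, let $\pi_{y,y'}$ be the periodization of the indicator function of $(y,y']$, and set $\pi_{y',y}=-\pi_{y,y'}$. Let $\Phi(t,y)$ be a continuous adapted process with $\Phi_y=\rho\fu$. Let $c(t)\in\R$ and $\Gamma(t,y)\in L^2(\T)$ be progressively measurable and locally bounded, with
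\[
\Gamma(t,y')-\Gamma(t,y)=\sqrt{\rho(t)}\,\pi_{y,y'} .
\]
We claim that the following two equations are equivalent:
\begin{align}
d\Phi&=(\fu_y-\fu\Phi_y-a\rho^\gamma+c)\,dt+\langle\Gamma,d\cW\rangle,\label{IE}\\
d\big(\Phi(t,X)-\log v\big)&=(c-p(v))\,dt+\langle\Gamma(t,X),d\cW\rangle .\label{IL}
\end{align}

First, \eqref{IE} is equivalent to
\begin{equation}\label{RE}
d\,e^{-\Phi}+\partial_y(\fu e^{-\Phi})\,dt=e^{-\Phi}\Big[\big(a\rho^\gamma-c+\tfrac12\|\Gamma\|_2^2\big)\,dt-\langle\Gamma,d\cW\rangle\Big].
\end{equation}
To see this, mollify either equation in $y$ and apply It\^o's formula at each point, with the function $e^{-s}$ in one direction and $-\log s$ in the other. The mollification can be removed because $\Phi$ and $e^{-\Phi}$ are bounded in $H^1_{\rm loc}$, the drifts are bounded in $H^{-1}_{\rm loc}+L^1_{\rm loc}$, and $\Gamma$ is continuous in $y$.

Equation \eqref{RE} has only one derivative in space. It may therefore be tested with $\varphi(\chi(t,y))$, $\varphi\in C_c^\infty(\R)$, which is adapted, bounded in $H^1$ and Lipschitz in time with values in $L^2$. Since $\chi_t+\fu\chi_y=0$, the transport terms cancel. Changing variables, we find that $Z=ve^{-\Phi(t,X)}$ satisfies
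\begin{equation}\label{RL}
dZ=Z\Big[\big(p(v)-c+\tfrac12\|\Gamma(t,X)\|_2^2\big)\,dt-\langle\Gamma(t,X),d\cW\rangle\Big]
\end{equation}
in $L^2_{\rm loc}$. Conversely, testing \eqref{RL} with $\psi(X(t,x))$, $\psi\in C_c^\infty(\R)$, gives \eqref{RE}. By the stochastic Fubini theorem, \eqref{RL} is a scalar linear equation for almost every $x$. Its solution is a stochastic exponential, so \eqref{RL} is equivalent to \eqref{IL}. This proves the claim.

\emph{Step 3: conclusion.} By Step 1, the increment between $x$ and $x'$ of the stochastic integral in \eqref{IL} is $\langle\pi_{x,x'},W(t)\rangle$. Also $\partial_x\Phi(t,X)=u$. Hence the $x$-derivative of \eqref{IL} is the second equation in \eqref{L1}. The $y$-derivative of \eqref{IE} is \eqref{E2}.

Let $(v,u)$ be the solution given by Theorem \ref{thmL} with $\kappa=0$, with data corresponding to $(\rho_0,\fu_0)$. Take $c=0$ and $\Gamma(t,y)=\sqrt\rho\,\pi_{X(t,0),y}$. By \eqref{L1}, the free additive function of time in $\Phi$ can be chosen so that \eqref{IL} holds. Then \eqref{IE} holds, and $(\rho,\fu)$ is a martingale solution. The moment bounds follow from
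\[
\int\rho\fu^2\,dy=\|u\|_2^2,\qquad\int\rho^\gamma\,dy=\int v^{1-\gamma}\,dx,\qquad\|\log\rho\|_\infty=\|\log v\|_\infty .
\]

Conversely, let $(\rho,\fu)$ be any martingale solution. Fix $\zeta\in C_c^\infty(\R)$ with integral one. Normalize $\Phi$ and $\Gamma$ by $\int_\R\zeta\Phi\,dy=0$ and $\int_\R\zeta\Gamma\,dy=0$, and put
\[
c=\int_\R\big(\zeta'\fu+\zeta(\rho\fu^2+a\rho^\gamma)\big)\,dy .
\]
The two sides of \eqref{IE} then have the same $y$-derivative and the same average against $\zeta$, so \eqref{IE} holds. Hence \eqref{IL} holds, and $(v,u)$ solves \eqref{L0} with the cylindrical Wiener process $W$. By Theorem \ref{thmL}, $(v,u)$, and with it $(\rho,\fu)$, is a fixed measurable function of $W$. Its law is therefore unique.
\end{proof}

\end{document}
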